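\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{hyperref}
\hypersetup{hidelinks}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Scal}{\operatorname{Scal}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\ct}{\operatorname{ct}}
\newcommand{\sn}{\operatorname{sn}}
\newcommand{\ddc}{dd^c}
\newcommand{\vol}{\,d\mu_g}
\newcommand{\FS}{\mathrm{FS}}
\numberwithin{equation}{section}
\title[Curvature integrals on K\"ahler manifolds]{Curvature integrals on K\"ahler manifolds with holomorphic sectional curvature bounded below}
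\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We prove that on a compact K\"ahler manifold with holomorphic sectional
curvature at least $-1$, the $L^1$ norm of the full curvature tensor on a
unit ball is bounded by a dimensional constant. No noncollapsing,
polarization, or Ricci bound is assumed. Under a positive lower bound
for the holomorphic sectional curvature we obtain a sharp statement:
the total scalar curvature is at most that of complex projective space,
and in complex dimension at least two equality characterizes the
Fubini--Study metric. This strengthens the volume comparison theorem of
Datar and Seshadri \cite{DS} for holomorphic sectional curvature, and it
bounds the $L^1$ distance to constant holomorphic sectional curvature
linearly by the volume deficit. The local estimate comes from convexity
of the K-energy and from rational curves of small area. The sharp estimate
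comes from counting lattice points in an Okounkov body.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:introduction}

The theorems of Gauss--Bonnet and Cohn-Vossen give a universal upper bound
for the total curvature of a nonnegatively curved surface. Yau
\cite[Problem~9]{Yau92} asked for analogues in higher dimensions. Estimates
of this kind underlie the K\"ahler pinching theorems of Liu--Ni
\cite{LiuNi}, Yin \cite{Yin}, and Deng--Ji \cite{DJ}; see also \cite{DPS}.
The basic local question is which lower curvature bounds force a
dimensional upper bound for the curvature integral over a unit ball.

Petrunin \cite{Petrunin} proved that a lower bound for the sectional
curvature suffices. A lower bound for the Ricci curvature does not, even
on compact manifolds \cite{XuCollapse}. If the volume of the ball is also
bounded below, the Ricci tensor is bounded in $L^1$. This was shown by
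Liu--Sz\'ekelyhidi \cite{LS} for polarized K\"ahler manifolds, by Jiang--Liu
\cite{JL} for all K\"ahler manifolds, and by Xu \cite{XuNoncollapse} for
Riemannian manifolds. We show that on a compact K\"ahler manifold the full
conclusion of Petrunin's theorem follows from a lower bound on the complex
lines alone. Write $H$ for the holomorphic sectional curvature.

\begin{theorem}\label{thm:local}
For every $n\geq1$ there is a constant $C(n)$ with the following property.
Let $(M^n,g,J)$ be a compact K\"ahler manifold of complex dimension $n$ with
$H\geq-1$. Then
\begin{equation}\label{eq:local}
 \int_{B_o(r)}|\Rm|\vol\leq C(n)\,r^{2n-2}
 \qquad\text{for all }o\in M,\ 0<r\leq1.
\end{equation}
If $H\geq0$, then \eqref{eq:local} holds for all $r>0$.
\end{theorem}

For a positive lower bound we find the optimal total scalar curvature.
Let $g_{\FS}$ be the Fubini--Study metric on $\PP^n$ with $H=2$. It has
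scalar curvature $2n(n+1)$ and volume $(2\pi)^n/n!$.

\begin{theorem}\label{thm:sharp}
Let $(M^n,g,J)$ be a connected complete K\"ahler manifold of complex dimension
$n\geq2$ with $H\geq2$. Then
\begin{equation}\label{eq:sharp}
 \int_M\Scal\vol\leq2n(n+1)\Vol(\PP^n,g_{\FS}).
\end{equation}
Equality holds if and only if $M$ is holomorphically isometric to
$(\PP^n,g_{\FS})$.
\end{theorem}

The hypothesis $H\geq2$ gives $\Scal\geq2n(n+1)$. Thus
Theorem~\ref{thm:sharp} contains the inequality
$\Vol(M)\leq\Vol(\PP^n,g_{\FS})$ and its rigidity, proved by Datar and
Seshadri \cite{DS}. It remains effective when the volume is small and the
curvature is large. A Riemannian counterpart of \eqref{eq:sharp} was proved
by Xu \cite{XuSharp} under a lower bound for the whole curvature operator.
Theorem~\ref{thm:sharp} also makes the volume rigidity quantitative.

\begin{corollary}\label{cor:stability}
Under the hypotheses of Theorem~\ref{thm:sharp}, let $\Rm_0$ be the algebraic
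curvature tensor of constant holomorphic sectional curvature $2$ formed
from $g$ and $J$. Then
\[
 \int_M|\Rm-\Rm_0|\vol\leq C(n)\bigl(\Vol(\PP^n,g_{\FS})-\Vol(M,g)\bigr).
\]
\end{corollary}

Rescalings of $g_{\FS}$ show that the linear rate is optimal.

The main obstacle is that a lower bound for $H$ gives no lower bound for the
Ricci curvature. It does not bound the topology either, since every rational
surface has a K\"ahler metric with $H>0$ \cite{Hitchin,Zhang}. We therefore
use no structure theory of limit spaces. The curvature hypothesis enters
through pointwise linear algebra and one radial maximum principle,
Lemma~\ref{lem:radial}. This principle is the mechanism of Liu's three circle
theorem \cite{Liu}. A Hessian estimate on one complex line is combined with
a Monge--Amp\`ere equation in \cite{Balls} to bound volumes of balls.

For Theorem~\ref{thm:local} we bound a curvature integral by the
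Monge--Amp\`ere mass of an auxiliary potential, a strategy used for the top
Ricci integral in \cite{DPS,Yin}. Our potential has a deep narrow well
carrying mass $V$. The geodesic from zero to this potential is an analytic
version of deformation to the normal cone of a point; compare \cite{RT}.
Its initial speed on the whole unit ball is comparable to the depth of the
well. Convexity of the K-energy then gives, in the limit of narrow wells,
\begin{equation}\label{eq:intro}
 \int_{B_o(1)}|\Rm|\vol\leq C(n)\,aV.
\end{equation}
Here $a\geq1$ is any number for which $a[\omega]-[\rho]$ is pseudoeffective,
where $\omega$ and $\rho$ are the K\"ahler and Ricci forms. The least such
$a$ can be arbitrarily large. In that case
Proposition~\ref{prop:curves} covers a dense set by rational curves of area
at most $C(n)/a$. These curves force $V\leq C(n)/a$ by
Proposition~\ref{prop:mass}, so the right side of \eqref{eq:intro} stays
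bounded.

For Theorem~\ref{thm:sharp} we identify the total scalar curvature with the
second coefficient of a Hilbert polynomial. The radial principle confines an
Okounkov body to the standard simplex. Lemma~\ref{lem:count} bounds the
second coefficient by the lattice surface area of this body, which need not
be a polytope. A mixed volume comparison in Lemma~\ref{lem:simplex} shows that
no convex subset of the simplex has larger lattice surface area than the
simplex itself.

Section~\ref{sec:preliminaries} fixes notation and collects the analytic
tools. Section~\ref{sec:curves} produces the rational curves, and
Section~\ref{sec:potential} constructs and estimates the potential.
Section~\ref{sec:lattice}, which is independent of these two sections, treats
the lattice point problem. The results stated above are proved in
Section~\ref{sec:conclusion}.

\section{Geometric and analytic preliminaries}\label{sec:preliminaries}

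\subsection{Conventions}
Manifolds are connected and have no boundary. We put
$\omega(X,Y)=g(JX,Y)$ and $\ddc=\ii\partial\bar\partial$, so that
$d\mu_g=\omega^n/n!$. The Ricci form satisfies $[\rho]=2\pi c_1(M)$, and
\[
 S\,\omega^n=n\,\rho\wedge\omega^{n-1},\qquad S=\tfrac12\Scal.
\]
For a unit vector $X$, the number $H(X)$ is the sectional curvature of the
plane spanned by $X$ and $JX$, and
\begin{equation}\label{eq:levi}
 \ddc F(X,JX)=\tfrac12\bigl(\nabla^2F(X,X)+\nabla^2F(JX,JX)\bigr).
\end{equation}
In this normalization $\omega_{\FS}=\ddc\log(1+|z|^2)$, and a line has area
$2\pi$. We abbreviate plurisubharmonic to PSH. A function $u$ is
$\omega$-PSH if its sum with each local potential of $\omega$ is PSH, and we
write $\omega_u=\omega+\ddc u$. A real $(1,1)$-class is pseudoeffective if it
contains a closed positive current.

By Berger's formula, the mean of $H$ over the unit sphere at a point is
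$\Scal/(n(n+1))$. An algebraic K\"ahler curvature tensor $R$ is determined
by its holomorphic sectional curvature $H_R$. Hence the mean of $|H_R|$ is a
norm on the finite-dimensional space of these tensors, and
\begin{equation}\label{eq:norm}
 H_R\geq0\quad\Longrightarrow\quad |R|\leq C(n)\Scal(R).
\end{equation}
Put $c_n=n(n+1)/2$. Applying \eqref{eq:norm} to $\Rm+\frac12\Rm_0$ gives
\begin{equation}\label{eq:norm-minus}
 H\geq-1\quad\Longrightarrow\quad S+c_n\geq0,\qquad
 |\Rm|\leq C(n)(S+c_n+1).
\end{equation}

\subsection{Radial barriers}
Let $\sn_\kappa$ solve $y''+\kappa y=0$ with $y(0)=0$ and $y'(0)=1$, and put
$\ct_\kappa=\sn_\kappa'/\sn_\kappa$. Write $d_p=d(p,\cdot)$.

\begin{lemma}\label{lem:radial}
Let $M$ be compact, with $H\geq\kappa$ on $B_p(R)$, where
$R\leq\pi/\sqrt\kappa$ if $\kappa>0$. Let $G\in C^\infty(0,R)$ satisfy
\[
 G'\geq0,\qquad G''+\ct_\kappa G'<-2.
\]
If $u$ is $\omega$-PSH, then $u-G(d_p)$ has no finite local maximum in
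$\{0<d_p<R\}$.
\end{lemma}
\begin{proof}
Suppose there is one at $q$. Let $\gamma:[0,\ell]\to M$ be a unit speed
minimizing geodesic from $p$ to $q$, and put $X=\gamma'(\ell)$. For small
$\varepsilon>0$, the function
$d^\varepsilon=\varepsilon+d(\gamma(\varepsilon),\cdot)$ is smooth near $q$
and touches $d_p$ from above there. We have
$\nabla^2d^\varepsilon(X,X)=0$. The field $J\gamma'$ is parallel, so the
index lemma applied to $\sn_\kappa(s-\varepsilon)J\gamma'(s)$ gives
$\nabla^2d^\varepsilon(JX,JX)\leq\ct_\kappa(\ell-\varepsilon)$. By
\eqref{eq:levi},
\[
 \ddc G(d^\varepsilon)(X,JX)
 \leq\tfrac12\bigl(G''(\ell)+\ct_\kappa(\ell-\varepsilon)G'(\ell)\bigr)<-1
\]
for small $\varepsilon$. On the other hand, $G(d^\varepsilon)$ plus a constant
touches $u$ from above at $q$. This forces
$\omega+\ddc G(d^\varepsilon)\geq0$ at $q$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:order}
Let $M$ be compact with $H\geq\kappa_0>0$, and let $L$ be a holomorphic line
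bundle with $2\pi c_1(L)=m[\omega]$, $m>0$. Every nonzero $s\in H^0(M,L)$
satisfies $\ord_ps\leq2m/\kappa_0$ at every point $p$.
\end{lemma}
\begin{proof}
Give $L$ a metric with curvature form $m\omega$. Then $u=m^{-1}\log|s|^2$ is
$\omega$-PSH. If the assertion fails, choose $0<\kappa<\kappa_0$ and $c$ with
$2/\kappa<c<m^{-1}\ord_ps$. By Tsukamoto's theorem \cite{Tsukamoto}, the
diameter is at most $\pi/\sqrt{\kappa_0}<\pi/\sqrt\kappa$. The function
\[
 G(t)=c\log\sin^2(\sqrt\kappa\,t/2)
\]
is increasing on $(0,\pi/\sqrt\kappa)$ and satisfies
$G''+\ct_\kappa G'=-c\kappa<-2$. Since $u-G(d_p)\to-\infty$ at $p$, it has a
finite maximum at another point. This contradicts Lemma~\ref{lem:radial}.
\end{proof}

\subsection{Geodesics and capacity}
Let $M$ be compact and let $\varphi$ be smooth with $\omega_\varphi>0$. By
Chen \cite{Chen00}, a weak geodesic $(\varphi_t)_{0\leq t\leq1}$ joins $0$ to
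$\varphi$. It is $C^1$ on $M\times[0,1]$, and
$(x,\zeta)\mapsto\varphi_{\operatorname{Re}\zeta}(x)$ is $\omega$-PSH on the
product of $M$ with a strip. In particular $\varphi_t(x)$ is convex in $t$.
Write $\dot\varphi_0$ for its derivative at $t=0$. The Monge--Amp\`ere energy
is affine along the geodesic, so
\begin{equation}\label{eq:affine}
 \int_M\dot\varphi_0\,\omega^n
 =E(\varphi):=\frac1{n+1}\sum_{j=0}^n\int_M\varphi\,\omega_\varphi^j\wedge\omega^{n-j}.
\end{equation}
Let $\bar S$ be the mean of $S$, and put
$\Theta=\sum_{j=0}^{n-1}\omega_\varphi^j\wedge\omega^{n-1-j}$. The K-energy is
\[
 \mathcal M(\varphi)=\int_M\log\frac{\omega_\varphi^n}{\omega^n}\,\omega_\varphi^n
   +\bar SE(\varphi)-\int_M\varphi\,\rho\wedge\Theta.
\]
It lies above its tangent at zero:
$\mathcal M(\varphi)\geq\int_M\dot\varphi_0(\bar S-S)\omega^n$. This is due to
Chen \cite{Chen09}, and it also follows from the convexity theorem of Berman
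and Berndtsson \cite[Section~3]{BB}. The terms with $\bar S$ cancel by
\eqref{eq:affine}, leaving
\begin{equation}\label{eq:kenergy}
 \int_M(-\dot\varphi_0)S\,\omega^n
 \leq\int_M\log\frac{\omega_\varphi^n}{\omega^n}\,\omega_\varphi^n
      +\int_M(-\varphi)\,\rho\wedge\Theta.
\end{equation}
Integration by parts shows that
$\int_M(-\varphi)\omega_\varphi^j\wedge\omega^{n-j}$ is nondecreasing in $j$.
Thus
\begin{equation}\label{eq:chain}
 \int_M(-\varphi)\,\omega_\varphi^j\wedge\omega^{n-j}
 \leq\int_M(-\varphi)\,\omega_\varphi^n\qquad(0\leq j\leq n).
\end{equation}

Write $D(s)$ for the closed polydisc $\{\max_j|z_j|\leq s\}\subset\CC^n$. If
$w$ is PSH on $\{|z_j|<R_j,\ 1\leq j\leq n\}$ and has oscillation at most $A$
there, then for $s<\min_jR_j$,
\begin{equation}\label{eq:capacity}
 \int_{D(s)}(\ddc w)^n\leq\frac{(2\pi A)^n}{\prod_j\log(R_j^2/s^2)}.
\end{equation}
Indeed, the Bedford--Taylor capacity \cite{BT} of $D(s)$ is the mass of its
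relative extremal function, which is
$-1+\max_j\log^+(|z_j|^2/s^2)/\log(R_j^2/s^2)$.

\section{The canonical class and rational curves of small area}\label{sec:curves}

In this section $(M^n,\omega)$ is any compact K\"ahler manifold. Put
\[
 a_0=\inf\{a\in\R:\ a[\omega]-[\rho]\text{ is pseudoeffective}\}.
\]
A \emph{ruling of area at most $A$ at $p$} is a holomorphic map
$e:\PP^1\times U\to M$, where $U$ is a neighborhood of $0$ in $\CC^{n-1}$,
such that $e(0,0)=p$, the map is locally biholomorphic at $(0,0)$, and
$\int_{\PP^1\times\{z'\}}e^*\omega\leq A$ for all $z'\in U$. The points
admitting such a ruling form an open set.

\subsection{Results from complex geometry}
We use the following four known facts.

\smallskip
(a) There are compact K\"ahler manifolds $Y,Z$, a modification $\pi:Y\to M$,
and a surjective holomorphic map $f:Y\to Z$ with connected fibers, such that
the general fiber is projective and rationally connected and $K_Z$ is
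pseudoeffective. Here $f$ is a model of the rational quotient \cite{Campana}.
Its base is not uniruled by \cite{GHS}, so $K_Z$ is pseudoeffective by Ou's
theorem \cite{Ou}.

\smallskip
(b) A fibration $f:Y\to Z$ of compact K\"ahler manifolds is a projective
morphism if $f^*:H^0(Z,\Omega_Z^2)\to H^0(Y,\Omega_Y^2)$ is an isomorphism
\cite[Theorem~3.1]{CH}.

\smallskip
(c) Let $f:Y\to Z$ be a projective surjection of complex manifolds with
connected fibers. Let $(N,h)$ be a line bundle with a smooth semipositive
metric, and suppose that $f_*(mK_{Y/Z}+N)\ne0$ for some $m\geq1$. Then the
fiberwise $L^{2/m}$ Bergman metric extends to a singular metric on
$mK_{Y/Z}+N$ with semipositive curvature current; see \cite{BP} and
\cite[Theorem~4.2.2]{PT}.

\smallskip
(d) On a projective manifold $F$, a real divisor class which is not
pseudoeffective has negative degree on a covering family of curves
\cite{BDPP}. If $C$ is an irreducible curve with $K_F\cdot C<0$ and $\xi$ is
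an ample class, then every point of $C$ lies on a rational curve $C'$ with
$\xi\cdot C'\leq2\dim F\,(\xi\cdot C)/(-K_F\cdot C)$ \cite{MM}. Every
rational curve through a very general point of $F$ is free
\cite[Theorem~II.3.11]{Kollar}.

\subsection{The area bound}
The next proposition combines these facts by an argument familiar in
K\"ahler birational geometry; compare \cite{CaoHoring}. An analytic approach
to the existence of rational curves is given in \cite{LSWZ}.

\begin{proposition}\label{prop:curves}
If $0<b<a_0$, then the points admitting a ruling of area at most $4\pi n/b$
are dense in $M$.
\end{proposition}
\begin{proof}
Take $Y,Z,f$ and the modification from (a). To avoid confusion with the
number $\pi$, denote the modification by $\mu$. Let $d$ be the dimension of
the general fiber $F$.

A holomorphic two-form on $Y$ is a pullback over a Zariski open subset of
$Z$, because $F$ is rationally connected. The form on this subset extends
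to $Z$: up to a constant it is the direct image of the product of the
original form with the $d$th power of a K\"ahler form, and this is a
$\bar\partial$-closed $(2,0)$-current. By (b) there is a relatively ample
line bundle $A$. The map
\[
 H^2(Y,\Q)\longrightarrow H^2(Z,\Q),\qquad
 \xi\longmapsto f_*(\xi\cdot A^d)/(A^d\cdot F),
\]
is a morphism of Hodge structures and a left inverse of $f^*$. Its kernel has
no $(2,0)$ part, and so is spanned by Chern classes of line bundles.
Consequently
\begin{equation}\label{eq:hodge}
 H^{1,1}(Y,\R)=f^*H^{1,1}(Z,\R)+\operatorname{NS}(Y)_\R.
\end{equation}

Fix $b<b'<a_0$. By \eqref{eq:hodge}, we can choose a K\"ahler form $\omega_Y$
such that $[\omega_Y]-\mu^*[\omega]$ is an arbitrarily small K\"ahler class
and
\[
 b'[\omega_Y]=2\pi c_1(L)+f^*[\theta].
\]
Here $L$ is a $\Q$-line bundle and $\theta$ is a smooth closed real
$(1,1)$-form on $Z$. The direct image under $\mu$ of
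\begin{equation}\label{eq:adjoint}
 2\pi c_1(K_Y)+b'[\omega_Y]
\end{equation}
is then close to $b'[\omega]-[\rho]$. The pseudoeffective cone is closed, and
direct images of positive currents are positive. We may therefore assume
that \eqref{eq:adjoint} is not pseudoeffective.

We claim that $f_*(m(K_{Y/Z}+L))=0$ whenever $m\geq1$ and $mL$ is a line
bundle. Suppose not, and give $mL$ a metric $h$ with curvature form
$m(b'\omega_Y-f^*\theta)$. On a ball in $Z$ write $\theta=\ddc q$. Then
$he^{-mq\circ f}$ has positive curvature, so (c) applies over this ball.
Multiplying $h$ by a positive function from the base multiplies the Bergman
metric by the same function. The Bergman metric of $h$ is therefore a global
singular metric with curvature at least $-mf^*\theta$. Thus
$2\pi c_1(K_{Y/Z})+b'[\omega_Y]$ is pseudoeffective. Adding
$2\pi f^*c_1(K_Z)$ makes \eqref{eq:adjoint} pseudoeffective. This
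contradiction proves the claim, and also shows that $d>0$.

It follows that $K_F+L|_F$ is not big on a very general fiber. Since $b<b'$
and $[\omega_Y]|_F$ is a real ample class, the class
$2\pi c_1(K_F)+b[\omega_Y]|_F$ is not pseudoeffective. By (d), the fiber is
covered by curves $C$ with $b\int_C\omega_Y<2\pi(-K_F\cdot C)$. Again by (d),
its very general point lies on a free rational curve $\gamma:\PP^1\to F$ with
\[
 \int_{\PP^1}\gamma^*\mu^*\omega\leq\int_{\PP^1}\gamma^*\omega_Y\leq4\pi n/b.
\]
The normal bundle of $F$ is trivial, so $\gamma^*TY$ is globally generated
and the deformations of $\gamma$ in $Y$ are unobstructed. At any point where
$\gamma$ is an immersion, a suitable deformation with $n-1$ parameters is
locally biholomorphic. If the image of this point is outside the exceptional
set of $\mu$, composition with $\mu$ gives the required ruling. The points
obtained in this way are dense.
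\end{proof}

\begin{lemma}\label{lem:data}
Put $a=\max\{a_0,4n\}$ and $\eta=4n/a\in(0,1]$. There is a quasi-PSH function
$\psi\leq0$ with
\begin{equation}\label{eq:psi}
 \rho\leq a\omega+\ddc\psi.
\end{equation}
Every nonempty open set contains a point $p$ such that $e^{-\psi}$ is
integrable near $p$ and, if $\eta<1$, there is a ruling of area at most
$2\pi\eta$ at $p$.
\end{lemma}
\begin{proof}
The class $a[\omega]-[\rho]$ is pseudoeffective, which gives $\psi$. The
points at which $e^{-\psi}$ is not locally integrable form a proper analytic
subset, the zero set of a multiplier ideal. If $\eta<1$, then $a=a_0$. Apply
Proposition~\ref{prop:curves} with $b=a/2$, for which $4\pi n/b=2\pi\eta$.
\end{proof}

\section{Potentials with small Monge--Amp\`ere mass}\label{sec:potential}

Fix $a,\eta,\psi,p$ as in Lemma~\ref{lem:data}. We construct a potential with
a narrow well at $p$ and estimate both sides of \eqref{eq:kenergy}. Curvature
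is used only in Lemma~\ref{lem:speed}.

\subsection{The auxiliary equation}
Choose holomorphic coordinates $z=(z_1,z')$ centered at $p$ and defined on a
neighborhood of $D(1)$. Choose them so that $e^{-\psi}$ is integrable there
and $\omega=\ddc q$ for a smooth function $q$. If $\eta<1$, use the
coordinates given by the ruling, after a linear rescaling, with $z_1$ an
affine coordinate on $\PP^1$. We write $|z'|$ for the maximum norm.

For small $\delta>0$ put
\[
 \Lambda=\log\delta^{-2},\qquad T=210\Lambda,\qquad\beta=n/\eta.
\]
Throughout this section $O(1)$ denotes a quantity bounded independently of
$\delta$. The bound may depend on $M$ and on all choices made so far. These
terms will disappear after division by $T$.

Take a smooth function $\chi$ with $0\leq\chi\leq1$, equal to one on
$D(\delta)$ and supported in $D(2\delta)$. By the theorem of Aubin and Yau
\cite{Yau78}, there is a smooth solution of
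\begin{equation}\label{eq:ma}
 \omega_\varphi^n=e^{\beta(\varphi+T\chi)}\omega^n,\qquad\omega_\varphi>0.
\end{equation}
This is Berman's regularization \cite{Berman} of the $\omega$-PSH envelope of
$-T\chi$. The maximum principle gives
\begin{equation}\label{eq:range}
 -T\leq\varphi\leq0.
\end{equation}
Put
\[
 w=\varphi+q,\qquad F=\frac{\omega_\varphi^n}{\omega^n},\qquad
 V=\int_{D(2\delta)}\omega_\varphi^n\leq\int_M\omega^n.
\]

\begin{lemma}\label{lem:depth}
On $D(2\delta)$ we have
\[
 \varphi+T\leq\eta\Lambda+O(1),\qquad\log F\leq n\Lambda+O(1).
\]
Outside $D(2\delta)$ we have $F=e^{\beta\varphi}\leq1$.
\end{lemma}
\begin{proof}
Let $m(s)=\max_{D(s)}w$, and let $x\in D(\delta/2)$ realize $m(\delta/2)$. The
polydisc $P$ of radius $\delta/2$ about $x$ lies in $D(\delta)$. The submean
inequality for the PSH function $e^{\beta(w+T)}$ and \eqref{eq:ma} give
\[
 e^{\beta(m(\delta/2)+T)}\leq O(1)\,\delta^{-2n}\int_P\omega_\varphi^n
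 \leq O(1)\,e^{n\Lambda}.
\]
Hence $m(\delta/2)+T\leq\eta\Lambda+O(1)$. The function $m$ is convex in
$\log s$, so \eqref{eq:range} gives
\[
 m(2\delta)-m(\delta/2)\leq\frac{\log4}{\log(1/(2\delta))}
       \bigl(m(1)-m(2\delta)\bigr)=O(1).
\]
This proves the first inequality. The other assertions follow from
\eqref{eq:ma}.
\end{proof}

\subsection{The mass of the well}

\begin{proposition}\label{prop:mass}
We have $\limsup_{\delta\to0}V\leq(424\pi)^n\eta$.
\end{proposition}
\begin{proof}
We first show that
\begin{equation}\label{eq:tube}
 0\leq\varphi+T\leq212\,\eta\Lambda+O(1)
 \qquad\text{on }\{|z_1|\leq1,\ |z'|\leq\delta^{1-\eta}\}.
\end{equation}
For $\eta=1$ this follows from \eqref{eq:range}. Suppose $\eta<1$, and let $e$
be the ruling. The forms $\omega_{z'}=e(\cdot,z')^*\omega$ on $\PP^1$ depend
smoothly on $z'$ and have mass at most $2\pi\eta$. There are therefore smooth
functions $h_{z'}$, uniformly bounded for $|z'|\leq1$, with
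$\omega_{z'}\leq\eta\,\omega_{\FS}+\ddc h_{z'}$. The function
\[
 v(z_1)=\varphi(e(z_1,z'))+h_{z'}(z_1)+\eta\log(1+|z_1|^2)
\]
is subharmonic on $\CC$, and $v-\eta\log|z_1|^2$ is bounded near infinity.
The maximum principle on $\{|z_1|\geq\delta\}\cup\{\infty\}$ gives
\[
 \max_{|z_1|\leq1}v\leq\max_{|z_1|\leq\delta}v+\eta\Lambda.
\]
By Lemma~\ref{lem:depth}, we obtain $w+T\leq2\eta\Lambda+O(1)$ for
$|z_1|\leq1$ and $|z'|\leq\delta$. We also have $w+T\leq T+O(1)$ on $D(1)$.
For fixed $z_1$, the maximum of $w$ over $|z'|\leq s$ is convex in $\log s$.
At $s=\delta^{1-\eta}$ this gives
\[
 w+T\leq(1-\eta)\,2\eta\Lambda+\eta T+O(1),
\]
which proves \eqref{eq:tube}.

Now apply \eqref{eq:capacity} to $w$ on the polydisc in \eqref{eq:tube}, with
$s=2\delta$. The result is
\[
 V\leq\frac{(2\pi)^n\bigl(212\,\eta\Lambda+O(1)\bigr)^n}
           {(\Lambda-\log4)(\eta\Lambda-\log4)^{n-1}}.
\]
Let $\Lambda\to\infty$.
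\end{proof}

\subsection{Energy and initial speed}
Let $\varphi_t$ be the weak geodesic from $0$ to $\varphi$. Convexity in $t$
gives $\dot\varphi_0\leq\varphi\leq0$.

\begin{lemma}\label{lem:energy}
We have
\begin{align}
 \int_M(-\dot\varphi_0)\,\omega^n&\leq TV+O(1),\label{eq:speed-mass}\\
 \int_M(-\dot\varphi_0)S\,\omega^n&\leq n(a+1)TV+O(1).\label{eq:speed-scalar}
\end{align}
\end{lemma}
\begin{proof}
Outside $D(2\delta)$ we have
$-\varphi F=-\varphi e^{\beta\varphi}\leq1/\beta$. Hence
\begin{equation}\label{eq:energy}
 \int_M(-\varphi)\,\omega_\varphi^n\leq TV+O(1).
\end{equation}
Together with \eqref{eq:affine} and \eqref{eq:chain}, this proves
\eqref{eq:speed-mass}. Lemma~\ref{lem:depth} bounds the entropy:
\begin{equation}\label{eq:entropy}
 \int_MF\log F\,\omega^n\leq\int_{D(2\delta)}F\log F\,\omega^n
 \leq n\Lambda V+O(1).
\end{equation}

Pair the inequality of currents \eqref{eq:psi} with the smooth positive form
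$(-\varphi)\Theta$. Since $\Theta$ is closed and
$\ddc\varphi\wedge\Theta=\omega_\varphi^n-\omega^n$, we get
\[
 \int_M(-\varphi)\,\rho\wedge\Theta
 \leq a\int_M(-\varphi)\,\omega\wedge\Theta+\int_M(-\psi)(F-1)\,\omega^n.
\]
The first term on the right is at most $naTV+O(1)$ by \eqref{eq:chain} and
\eqref{eq:energy}. The integrand of the second is nonpositive outside
$D(2\delta)$. Inside $D(2\delta)$, Young's inequality bounds it by
$F\log F+e^{-\psi}$. The second term is thus at most $n\Lambda V+O(1)$.
Substitute these bounds and \eqref{eq:entropy} into \eqref{eq:kenergy}, and
use $2\Lambda\leq T$.
\end{proof}

\begin{lemma}\label{lem:speed}
Suppose $H\geq-1$ on $B_p(3)$. For all sufficiently small $\delta$,
\[
 -\dot\varphi_0\geq T/2\qquad\text{on }B_p(3).
\]
\end{lemma}
\begin{proof}
By Kiselman's minimum principle \cite{Kiselman}, the continuous function
\[
 u=\inf_{0<t<1}\bigl(\varphi_t+tT/2\bigr)
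\]
is $\omega$-PSH. It satisfies $u\leq0$ and $u\leq\varphi+T/2$. By
Lemma~\ref{lem:depth},
\begin{equation}\label{eq:u-well}
 u\leq-104\Lambda+O(1)\qquad\text{on }D(\delta).
\end{equation}
Define
\[
 G(s)=202\log\tanh(s/2)-2\cosh s+G_0,
\]
where the constant $G_0$ is chosen so that $G(3)=0$. Since $\sinh^23<101$,
on $(0,3]$ we have
\[
 G'=\frac{202}{\sinh s}-2\sinh s>0,\qquad
 G''+G'\coth s=-4\cosh s<-2.
\]
There is $c>0$, independent of $\delta$, such that $D(\delta)$ contains
$\{d_p\leq c\delta\}$. We have $G(c\delta)=-101\Lambda+O(1)$. For small
$\delta$, \eqref{eq:u-well} therefore gives $u\leq G(c\delta)<0$ on
$\{d_p\leq c\delta\}$. Also $u\leq G(d_p)$ where $d_p=3$.
Lemma~\ref{lem:radial} now gives $u\leq G(d_p)$ on
$\{c\delta\leq d_p\leq3\}$. Thus $u<0$ on all of $B_p(3)$.

For $x\in B_p(3)$ there is consequently a time $t>0$ with
$\varphi_t(x)<-tT/2$. Convexity gives $t\dot\varphi_0(x)\leq\varphi_t(x)$,
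and the assertion follows.
\end{proof}

\section{Lattice points and the first Chern class}\label{sec:lattice}

In this section $n\geq2$. A convex body is a compact convex set with
nonempty interior, and $|\Delta|$ is its volume. For a primitive vector
$\nu\in\Z^n$, let $\sigma_\nu(\Delta)$ be the $(n-1)$-dimensional measure of
the face on which $\nu\cdot x$ is minimal, divided by the Euclidean length
$|\nu|$. The \emph{lattice surface area} is
\[
 \sigma(\Delta)=\sum_{\nu\text{ primitive}}\sigma_\nu(\Delta).
\]
It is finite, being at most the ordinary surface area.

\subsection{The second term in a lattice point count}
For a lattice polytope the next statement is an equality, by Ehrhart's
formula. We need the inequality for arbitrary convex bodies, and prove it by
the classical method of smoothing and Poisson summation.

\begin{lemma}\label{lem:count}
For every convex body $\Delta\subset\R^n$,
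\[
 \limsup_{k\to\infty}\frac{\#(k\Delta\cap\Z^n)-k^n|\Delta|}{k^{n-1}}
 \leq\frac12\sigma(\Delta).
\]
\end{lemma}
\begin{proof}
Fix an interior point $x_0$ and $\varepsilon>0$. Let $\vartheta$ be a smooth
even probability density supported in $\varepsilon(\Delta-x_0)$. Put
\[
 t=k+\varepsilon,\qquad
 K=k\Delta+\varepsilon(\Delta-x_0)=t\Delta-\varepsilon x_0.
\]
The function $\mathbf1_K*\vartheta$ is nonnegative and equals one on
$k\Delta$. Write $\mathrm e(s)=\exp(2\pi\ii s)$ and
$\widehat f(m)=\int f(x)\mathrm e(-m\cdot x)\,dx$. Poisson summation gives
\begin{equation}\label{eq:poisson}
 \#(k\Delta\cap\Z^n)\leq t^n|\Delta|
   +\sum_{m\in\Z^n\setminus\{0\}}\widehat\vartheta(m)\widehat{\mathbf1_K}(m).
\end{equation}

Choose one vector $\nu$ from each pair of opposite primitive vectors, and
write $m=j\nu$ with $j\in\Z\setminus\{0\}$. Let $[s_-,s_+]$ be the range of
$\nu\cdot x$ on $\Delta$. Let $A(s)$ be the $(n-1)$-dimensional measure of
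$\Delta\cap\{\nu\cdot x=s\}$, divided by $|\nu|$. On $[s_-,s_+]$ the function
$A^{1/(n-1)}$ is upper semicontinuous, and it is concave by Brunn's theorem.
Hence $A$ is absolutely continuous there, with
\[
 A(s_-)=\sigma_\nu,\qquad A(s_+)=\sigma_{-\nu},\qquad
 \int|A'|\leq2\max A\leq C(\Delta).
\]
Integration by parts gives
\[
 \widehat{\mathbf1_K}(j\nu)
 =\frac{t^{n-1}\mathrm e(j\varepsilon\nu\cdot x_0)}{2\pi\ii\,j}
  \Bigl(\sigma_\nu\mathrm e(-jts_-)-\sigma_{-\nu}\mathrm e(-jts_+)
       +\int_{s_-}^{s_+}A'(s)\mathrm e(-jts)\,ds\Bigr).
\]
The last integral is uniformly bounded, and it tends to zero as $t\to\infty$
by the Riemann--Lebesgue lemma. Since
$\sum_m|\widehat\vartheta(m)|<\infty$, these integrals contribute
$o(k^{n-1})$ to \eqref{eq:poisson}.

For the two boundary terms, the Fourier series of the fractional part
$\{\cdot\}$ gives
\[
 \sum_{j\ne0}\frac{\widehat\vartheta(j\nu)\,\mathrm e(js)}{2\pi\ii\,j}
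 =\int\Bigl(\frac12-\{s-\nu\cdot y\}\Bigr)\vartheta(y)\,dy
 \in\Bigl[-\frac12,\frac12\Bigr]
 \qquad(s\in\R).
\]
The pair $\pm\nu$ therefore contributes at most
$t^{n-1}(\sigma_\nu+\sigma_{-\nu})/2$. The upper limit in the statement is
thus at most $n\varepsilon|\Delta|+\sigma(\Delta)/2$. Let
$\varepsilon\downarrow0$.
\end{proof}

\subsection{Convex bodies in the standard simplex}
Let $\Sigma=\{x_i\geq0,\ \sum_ix_i\leq1\}$ and $\mathbf e=(1,\ldots,1)$. The
primitive inner normals of $\Sigma$ are $e_1,\ldots,e_n,-\mathbf e$.

\begin{lemma}\label{lem:simplex}
Every convex body $\Delta\subset\Sigma$ satisfies
$(n-1)!\,\sigma(\Delta)\leq n+1$. If $\Delta_j\subset\Sigma$ are convex
bodies with $(n-1)!\,\sigma(\Delta_j)\to n+1$, then $|\Delta_j|\to1/n!$.
\end{lemma}
\begin{proof}
The simplex $Q=(n+1)\Sigma-\mathbf e$ contains the origin in its interior.
With the convention $\nu_0=0$, its support function satisfies
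\[
 h_Q(-\nu)=\sum_{i=0}^n\bigl(\nu_i-\min_{0\leq l\leq n}\nu_l\bigr).
\]
For nonzero $\nu\in\Z^n$ this is a positive integer. It equals one exactly for
the $n+1$ inner normals of $\Sigma$. Let $\sigma'(\Delta)$ be the sum of
$\sigma_\nu(\Delta)$ over all other primitive vectors. Let $S_\Delta$ be the
surface area measure, and let $\mathsf V$ denote mixed volume. The integral
formula for mixed volumes and their monotonicity
\cite[Section~5.1]{Schneider} give
\begin{equation}\label{eq:mixed}
\begin{split}
 \sigma(\Delta)+\sigma'(\Delta)
 &\leq\sum_\nu h_Q(-\nu)\sigma_\nu(\Delta)
 \leq\int_{S^{n-1}}h_Q\,dS_\Delta\\
 &=n\mathsf V(\Delta,\ldots,\Delta,Q)
 \leq n\mathsf V(\Sigma,\ldots,\Sigma,Q)=\frac{n+1}{(n-1)!}.
\end{split}
\end{equation}
This proves the first assertion.

For the second, \eqref{eq:mixed} gives $\sigma'(\Delta_j)\to0$. If $\nu$ is an
inner normal of $\Sigma$, the corresponding face of $\Delta_j$ lies in a slice
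of $\Sigma$ parallel to a facet. This slice is a homothetic copy of the facet
with ratio at most one, so $(n-1)!\,\sigma_\nu(\Delta_j)\leq1$. All $n+1$ of
these numbers must therefore tend to one. Since $n\geq2$, the ratios tend to
one, and the faces converge to the facets of $\Sigma$ in the Hausdorff metric.
Convexity gives $\Delta_j\to\Sigma$.
\end{proof}

\subsection{An inequality for polarized manifolds}
We now compare the sections of a line bundle with the lattice points of an
Okounkov body. Such comparisons are also used, for stability thresholds, in
\cite{JRT}.

\begin{proposition}\label{prop:chern}
Let $L$ be an ample line bundle on a projective manifold $M^n$, let $p\in M$,
and suppose that $\ord_ps\leq k\tau$ for all $k\geq1$ and all nonzero
$s\in H^0(M,kL)$. Then there is a convex body $\Delta\subset\Sigma$ with
\begin{equation}\label{eq:chern}
 \frac{L^n}{\tau^n}=n!\,|\Delta|,\qquad
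 \frac{c_1(M)\cdot L^{n-1}}{\tau^{n-1}}\leq(n-1)!\,\sigma(\Delta)\leq n+1.
\end{equation}
\end{proposition}
\begin{proof}
Choose coordinates centered at $p$ and a local frame of $L$. Order the
exponents in $\Z_{\geq0}^n$ first by total degree and then
lexicographically. For a nonzero section $s$ of $kL$, let $v(s)$ be the least
exponent in its Taylor series. Then $v(ss')=v(s)+v(s')$, and the total degree
of $v(s)$ is $\ord_ps$. By Gaussian elimination, the set
$\Gamma_k=v(H^0(M,kL)\setminus\{0\})$ has exactly $h^0(M,kL)$ elements.

Let $\Delta_L$ be the closed convex hull of $\bigcup_k\Gamma_k/k$. The
hypothesis gives $\Delta_L\subset\tau\Sigma$. For all large $k$ the sections
of $kL$ generate first jets, so $\Gamma_k$ contains $0,e_1,\ldots,e_n$. The
graded semigroup of the $\Gamma_k$ thus generates $\Z^{n+1}$. Okounkov's volume
formula \cite[Proposition~2.1]{LM}, \cite{KK} gives
\[
 |\Delta_L|=\lim_{k\to\infty}k^{-n}\#\Gamma_k=L^n/n!.
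\]
Since $\Gamma_k\subset k\Delta_L\cap\Z^n$, Riemann--Roch and Serre vanishing
yield
\[
 k^n|\Delta_L|+\frac{c_1(M)\cdot L^{n-1}}{2(n-1)!}\,k^{n-1}+O(k^{n-2})
 =h^0(M,kL)\leq\#(k\Delta_L\cap\Z^n).
\]
Lemma~\ref{lem:count} now gives
$c_1(M)\cdot L^{n-1}\leq(n-1)!\,\sigma(\Delta_L)$. Put
$\Delta=\tau^{-1}\Delta_L$ and apply Lemma~\ref{lem:simplex}.
\end{proof}

\section{Proofs of the main theorems}\label{sec:conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
In both cases of the theorem, the metric $r^{-2}g$ has $H\geq-1$. It suffices
therefore to treat $r=1$. Choose the point $p$ of Lemma~\ref{lem:data} in
$B_o(1)$, so that $B_o(1)\subset B_p(3)$. By \eqref{eq:norm-minus}, the
function $S+c_n+1$ is positive on $M$. Since $-\dot\varphi_0\geq0$,
Lemmas~\ref{lem:speed} and \ref{lem:energy} give
\begin{align*}
 \frac T2\int_{B_o(1)}(S+c_n+1)\,\omega^n
 &\leq\int_M(-\dot\varphi_0)(S+c_n+1)\,\omega^n\\
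 &\leq\bigl(n(a+1)+c_n+1\bigr)TV+O(1).
\end{align*}
Divide by $T$ and let $\delta\to0$. By Proposition~\ref{prop:mass} and the
relations $a\eta=4n$ and $\eta\leq1$,
\[
 \int_{B_o(1)}(S+c_n+1)\,\omega^n\leq2(424\pi)^n(4n^2+n+c_n+1).
\]
The second inequality in \eqref{eq:norm-minus} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
The manifold is compact by \cite{Tsukamoto}. By Yang's theorem \cite{Yang}, a
compact K\"ahler manifold with $H>0$ is projective and rationally connected.
In particular $H^{2,0}(M)=0$, so rational classes are dense in
$H^{1,1}(M,\R)$. Put $\alpha=[\omega]/2\pi$. Then
\begin{equation}\label{eq:total}
 \int_M\Scal\vol=\frac{2(2\pi)^n}{(n-1)!}\,c_1(M)\cdot\alpha^{n-1}.
\end{equation}

Choose K\"ahler forms $\omega_j\to\omega$ in $C^\infty$ whose classes
$\alpha_j=[\omega_j]/2\pi$ are rational. Their holomorphic sectional
curvatures are bounded below by positive numbers $\kappa_j\to2$. Take ample
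line bundles $L_j$ with $c_1(L_j)=m_j\alpha_j$. By Lemma~\ref{lem:order},
Proposition~\ref{prop:chern} applies to $L_j$ with $\tau=2m_j/\kappa_j$. It
gives convex bodies $\Delta_j\subset\Sigma$ such that
\begin{equation}\label{eq:approx}
\begin{gathered}
 (\kappa_j/2)^n\alpha_j^n=n!\,|\Delta_j|,\\
 (\kappa_j/2)^{n-1}c_1(M)\cdot\alpha_j^{n-1}
 \leq(n-1)!\,\sigma(\Delta_j)\leq n+1.
\end{gathered}
\end{equation}
In the limit $c_1(M)\cdot\alpha^{n-1}\leq n+1$. By \eqref{eq:total}, this is
\eqref{eq:sharp}.

Suppose equality holds. Then $(n-1)!\,\sigma(\Delta_j)\to n+1$.
Lemma~\ref{lem:simplex} and the first line of \eqref{eq:approx} give
$\alpha^n=1$, that is, $\Vol(M,g)=\Vol(\PP^n,g_{\FS})$. The nonnegative
function $\Scal-2n(n+1)$ then has integral zero, and so vanishes identically.
Applying \eqref{eq:norm} to $\Rm-\Rm_0$ gives $H\equiv2$. The universal cover
of $M$ is therefore $(\PP^n,g_{\FS})$, and equality of the volumes shows that
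the covering is trivial. The converse is immediate.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:stability}]
By \eqref{eq:norm}, we have $|\Rm-\Rm_0|\leq C(n)(\Scal-2n(n+1))$.
Theorem~\ref{thm:sharp} gives
\[
 \int_M\bigl(\Scal-2n(n+1)\bigr)\vol
 \leq2n(n+1)\bigl(\Vol(\PP^n,g_{\FS})-\Vol(M,g)\bigr).\qedhere
\]
\end{proof}

\begin{remark}\label{rem:scope}
The form of \eqref{eq:local} cannot be improved in the obvious ways. Products
of a small round $\PP^1$ with a flat torus show that there is no dimensional
bound for the $L^p$ norm with $p>1$, or for the average of $|\Rm|$ over a unit
ball. They also show that the power $r^{2n-2}$ is optimal.

For $r=1$ the proof needs $H\geq-1$ only on $B_o(4)$, together with
$\Scal\geq-n(n+1)$ on $M$. Compactness of $M$ is used in
\eqref{eq:kenergy}, in \eqref{eq:ma}, and in Proposition~\ref{prop:curves}.
We have not proved \eqref{eq:local} for complete noncompact manifolds. In
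particular, Yau's asymptotic question for open manifolds with $H\geq0$ is not
settled here.
\end{remark}

\end{document}
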